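\documentclass[12pt]{amsart}
\usepackage[total={6.5in,8.75in}, top=1.2in, left=1.0in, includefoot]{geometry}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\gb}{\overline{\mathfrak{g}}}
\newcommand{\Gb}{\overline{G}}
\newcommand{\Xb}{\overline{X}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\GL}{\mathrm{GL}}
\begin{document}

\title{Specialization of monodromy group and effective height bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\rho$ be an $\ell$-adic representation of the fundamental group of a curve $X$ over a number field $k$, unramified at almost all primes, whose geometric monodromy has perfect Lie algebra. Cadoret and Tamagawa deduced from the Mordell conjecture that only finitely many points of $X(k)$ have non-open Galois image. We make this finiteness effective for every semistable $\rho$ on a curve of genus at most one. The height of a closed point of given degree with non-open image is bounded by an effective polynomial in the discriminant of its residue field. This applies to all semistable abelian schemes over such curves and to all Lefschetz pencils with odd-dimensional fibres. The main step, valid in every genus, is that such points are almost integral.
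\end{abstract}

\maketitle

\textbf{\S0. Introduction}

Let $X$ be a smooth geometrically connected curve over a number field $k$, let $\Xb$ be its smooth compactification, and let $g$ be the genus. The geometric points of $\Xb\setminus X$ are called cusps. Let
\[
\rho:\pi_1(X)\rightarrow \GL_m(\Z_\ell)
\]
be a continuous representation. We always assume that $\rho$ extends to a model of $X$ over $\mathcal{O}_k[1/S]$ for a finite set $S$ of primes. This holds for the Tate module of an abelian scheme, and for the cohomology modulo torsion of any smooth proper family. We call $\rho$ \emph{semistable} if its local monodromy at every cusp is unipotent.

Put $G:=\rho(\pi_1(X))$ and $\Gb:=\rho(\pi_1(X_{\overline{k}}))$. A point $x\in X(\overline{k})$, joined to the base point by an \'etale path on $X_{\overline{k}}$, gives a map $\mathrm{Gal}(\overline{k}/k(x))\rightarrow G$, whose image we denote by $G_x$. The Lie algebras of these groups are $\mathfrak{g}$, $\gb$ and $\mathfrak{g}_x$. Since $[G:\Gb G_x]\leq [k(x):k]$, the exceptional set has two descriptions:
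\[
X_\rho:=\{x\in X(\overline{k})\mid \mathfrak{g}_x\neq\mathfrak{g}\}=\{x\in X(\overline{k})\mid \gb\not\subset\mathfrak{g}_x\}.
\]

Suppose $\gb$ is perfect. Cadoret and Tamagawa [9, 10] proved that $X_\rho$ has finitely many points of bounded degree, and that $[G:G_x]$ is bounded on the other points of bounded degree. Hui [18] proved that $X_\rho$ does not depend on $\ell$ when $\rho$ comes from an abelian scheme. The finiteness comes from Faltings' theorems applied to covers of large genus, and it gives no bound for the heights of the exceptional points. Height bounds have been obtained from $G$-functions, under hypotheses on the degeneration, for fibres with extra endomorphisms or algebraic cycles (Andr\'e [1 Chap. X], Daw and Orr [12], Urbanik [22]). These use relations between periods, which a point of $X_\rho$ is not known to provide.

Write $H(x):=1+h(t(x))$, where $h$ is the absolute logarithmic Weil height and $t$ is a fixed non-constant function on $\Xb$. Let $d$ and $\Delta$ be the degree and the absolute value of the discriminant of $k(x)/\Q$. Our main result (Theorem 2.3) concerns the genera $g\leq 1$, the only ones in which $X(k)$ can be infinite. It states that if $\rho$ is semistable and $\gb$ is perfect, then
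\[
H(x)\leq C(d)\,\Delta^{\kappa}\qquad\text{for all }x\in X_\rho,
\]
with effective $C(d)$ and $\kappa$. It also bounds $[G:G_x]$ effectively at all points of larger height. No condition is placed on the type of $\gb$ or on the rank of the degenerations, and the Mordell conjecture is not used.

The starting point is Serre's use of inertia at a prime where an elliptic curve has non-integral $j$-invariant [21 Chap. IV]. In higher rank one such prime does not force an open image. We show that all of them together do, unless they account for a negligible part of the height (Theorem 1.6). Baker's method, through the unit equation, then bounds the remaining points. The height inequality we need is a form of Bombieri's [5] with constants polynomial in the degree of a cover. We derive it from the Hodge index theorem, using Green functions of discs as in Bost [7]. The methods of Baker and Runge were applied to integral points on modular curves by Bilu [3] and by Bilu and Parent [4].

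We obtain no height bound when $g\geq2$ or when all local monodromies are finite. For families other than abelian schemes our bound depends on $\ell$, and we do not prove that $X_\rho$ is independent of $\ell$.

\bigskip
\textbf{\S1. Points of $X_\rho$ are almost integral}

The letters $C,\delta,\kappa$ denote positive constants which may change from line to line. They can be computed from $k,X,t,S,\ell,m$ and the restriction of $\rho$ to $\pi_1(X_{\overline{k}})$. For a smooth proper family this restriction is given by finitely many integer matrices. Constants written $C(d)$ may also depend on $d$.

Let $w$ run over the places of $\overline{\Q}$, with $|\cdot|_w$ extending a standard absolute value of $\Q$. If $F(w)$ depends only on the place $v$ of a number field $K$ below $w$, put
\[
\int F\,dw:=\frac{1}{[K:\Q]}\sum_v[K_v:\Q_v]F(v).
\]
We write $w\in S$ if $w$ is archimedean or lies over a prime of $S$. We recall two theorems.

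\textbf{Theorem 1.1.} (Faltings, Hriljac; see Yuan and Zhang [23 Thm. 1.3]) Let $Y$ be a smooth projective geometrically connected curve over a number field, and let $\overline{M}$ be an integrable adelic $\Q$-line bundle on $Y$ in the sense of [24]. If $\deg M=0$, then $\overline{M}^2\leq0$.

\textbf{Theorem 1.2.} (Dwork and Robba [16 Thm. 3.1], see also [20 \S2]; Berkovich [2 \S6.3]) Suppose a finite cover of $\mathbb{P}^1$ of degree $\nu$ over $\mathbb{C}_p$ is \'etale over the disc $|z-a|<r$. Then it is trivial over $|z-a|<r/(2\nu)$. If its monodromy group has order prime to $p$, it is trivial over $|z-a|<r$.

In this section we enlarge $k$ and $S$ so that the following hold.
\begin{itemize}
\item $\Xb$ has a smooth projective model over $\mathcal{O}_k[1/S]$, the cusps extend to disjoint sections, and $\rho$ extends to their complement $\mathcal{X}$.
\item For each cusp $c$ there is a finite map $t_c$ from this model to $\mathbb{P}^1$ whose divisor of zeros is $(\deg t_c)c$. The branch points of $t_c$ and the images of the cusps lie in $B_c\cup\{\infty\}$, where $B_c\subset k$ is finite and the points of $B_c\cup\{\infty\}$ are distinct modulo every $w\notin S$.
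\item $S$ contains $2$, $\ell$, the primes dividing $|\GL_m(\mathbb{F}_\ell)|$, and the primes up to $\deg t_c$.
\end{itemize}
Such $t_c$ exist by Riemann--Roch. Let $w\notin S$. If $x$ and $c$ have the same reduction at $w$, we say that $x$ \emph{meets} $c$ at $w$. In that case, with $u$ a local equation of $c$ on the model and $v$ the place of $k(x)$ below $w$, put
\[
(x\cdot c)_w:=-\log|u(x)|_w,\qquad b_w:=\mathrm{ord}_v\,u(x).
\]
Otherwise put $(x\cdot c)_w:=0$. The failure of $x$ to be $S$-integral with respect to $c$ is measured by
\[
\lambda_c(x):=\int_{w\notin S}(x\cdot c)_w\,dw\ \leq\ h(t_c(x))\ \leq\ CH(x).
\]

Let $\Lambda:=\gb\cap M_m(\Z_\ell)$ and $\Lambda^\vee:=\mathrm{Hom}(\Lambda,\Z_\ell)$. We call $\phi\in\Lambda^\vee$ primitive if it is surjective. The group $G$ acts on $\Lambda$ by conjugation, so $\Lambda$ defines a lisse sheaf on $\mathcal{X}$. For each cusp $c$ choose a topological generator $\gamma_c\in\Gb$ of a local monodromy group at $c$, and put
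\[
N_c:=\log(\gamma_c^{e_0})\in\Lambda,\qquad e_0:=|\GL_m(\Z/\ell^2)|.
\]
It is well defined up to $\Gb$-conjugacy and multiplication by $\Z_\ell^\times$. Throughout, $n$ is a power of $\ell$. For $\phi\in\Lambda^\vee$ define
\[
\theta_c(\phi,n):=\mathrm{vol}\{\sigma\in\Gb\mid \phi(\Ad(\sigma)N_c)\equiv0 \bmod n\},
\]
where $\mathrm{vol}$ is the Haar probability measure. Let $Y_n\rightarrow\Xb_{\overline{k}}$ be the connected Galois cover, \'etale over $X_{\overline{k}}$, whose group is the image of $\Gb$ in $\GL_m(\Z/n)$.

\textbf{Lemma 1.3.} Let $x\in X(\overline{k})$. To each $w\notin S$ at which $x$ meets a cusp one can attach an element $N_w\in\Lambda$, so that the following hold.

(i) $\exp(b_wN_w)\in G_x$. In particular $N_w\in\mathfrak{g}_x\cap\gb$.

(ii) Let $y\in Y_n$ lie over $x$, and suppose $\phi(N_w)\equiv0\bmod n$ whenever $x$ meets $c$ at $w$. Then there is a set $\mathcal{E}$, consisting of a proportion $\theta_c(\phi,n)$ of the points of $Y_n$ over $c$, with this property: whenever $x$ meets $c$ at $w$, the connected component containing $y$ of the preimage of the $w$-adic residue disc of $c$ contains a point of $\mathcal{E}$.

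\textbf{Proof.} Suppose $x$ meets $c$ at $w$. Let $R$ be the ring of integers of the completed maximal unramified extension of $k_w$, and consider $Z:=\mathrm{Spec}\,R[[u]][1/u]\rightarrow\mathcal{X}$. By Abhyankar's lemma [17 XIII 5.3], every connected finite \'etale cover of $Z$ is obtained by adjoining a root of $u$ of order prime to the residue characteristic. Hence the monodromy of $\rho$ on $Z$ is topologically generated by a local monodromy $\gamma$ at $c$. The element $N:=\log(\gamma^{e_0})$ commutes with $\gamma$, so it defines a section of the sheaf $\Lambda$ over $Z$. Let $N_w$ be its value at $x$. The inertia group of $k(x)$ at $w$ acts on the roots of $u(x)$ by the $b_w$-th power of the tame character. Its image is therefore generated by $\gamma^{b_w}$, which proves (i).

Let $\mathcal{X}_n\rightarrow\mathcal{X}$ be the Galois cover defined by $\rho\bmod n$. Then $Y_n$ is the compactification of one of its geometric components. The point $y$ trivializes $\Lambda/n\Lambda$ on $\mathcal{X}_n$. In this trivialization the local monodromy at a point $P\in Y_n$ over $c$ gives an element $N_P\in\Lambda/n\Lambda$, defined up to a unit. It is a $\Gb$-conjugate of $N_c$, and the deck group permutes the points $P$ transitively while conjugating the $N_P$. So $\mathcal{E}:=\{P\mid\phi(N_P)\equiv0\bmod n\}$ has proportion $\theta_c(\phi,n)$. Each connected component of $\mathcal{X}_n\times_{\mathcal{X}}Z$ is a Kummer cover, and corresponds to a $w$-adic disc containing exactly one point over $c$. The section $N\bmod n$ is constant on each component. If $P$ is the point over $c$ in the disc of $y$, then $N_P\equiv N_w$ up to a unit, and so $P\in\mathcal{E}$.~$\square$

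\textbf{Proposition 1.4.} Let $x\in X(\overline{k})$ and $\phi\in\Lambda^\vee$. If $\phi(N_w)\equiv0\bmod n$ whenever $x$ meets $c$ at $w$, then
\[
\lambda_c(x)\leq C\big(\theta_c(\phi,n)H(x)+n^{3m^2}H(x)^{1/2}\big).
\]

\textbf{Proof.} Write $H=H(x)$, $\theta=\theta_c(\phi,n)$ and $a=t_c(x)$. If $a\in B_c\cup\{\infty\}$ then $\lambda_c(x)\leq C$, so we exclude this case. Take $y$ and $\mathcal{E}$ as in Lemma 1.3. Let $\pi:Y=Y_n\rightarrow\mathbb{P}^1$ be the composite with $t_c$, and let $\nu\leq Cn^{m^2}$ be its degree. All zeros of $\pi$ have the same multiplicity $e\leq\nu$. The monodromy group of $\pi$ lies in the wreath product of $\GL_m(\Z/n)$ with the symmetric group on $\deg t_c$ letters, so its order is divisible only by primes of $S$. We work over a number field $K$ over which $Y$, $\pi$, $y$ and the zeros of $\pi$ are defined. No estimate will depend on $K$.

\emph{Step 1: discs.} Put $\eta_w=1/2$ for archimedean $w$, $\eta_w=p^{-2\nu}$ for $w$ over a prime $p\in S$, and $\eta_w=1$ otherwise. For $\alpha\in\overline{k}$ let $r_w(\alpha)$ be the minimum of $1$ and the numbers $|\alpha-\beta|_w$, $\beta\in B_c\setminus\{\alpha\}$. Then
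\begin{equation}\tag{1.1}
\int\log\eta_w\,dw\geq-C\nu,\qquad\int\log r_w(\alpha)\,dw\geq-C(1+h(\alpha)).
\end{equation}
By Theorem 1.2, or by simple connectedness if $w$ is archimedean, $\pi$ is trivial over the open disc with centre $a$ and radius $\eta_wr_w(a)$. Let $U_w(y)$ be the sheet containing $y$.

Next pull $\pi$ back along $z\mapsto z^e$ and normalize. The result is \'etale over $|z|_w<r_w(0)^{1/e}$, and hence trivial over $|z|_w<\eta_wr_w(0)^{1/e}$. It follows that the region $|\pi|_w<\eta_w^er_w(0)$ of $Y$ is a disjoint union of open discs $U_w(P)$, one for each zero $P$ of $\pi$, and that on $U_w(P)$ the function $\pi$ is the $e$-th power of a coordinate. For $w\notin S$ we have $\eta_w=r_w(0)=1$, and these are the discs of Lemma 1.3.

\emph{Step 2: adelic divisors.} Let $P$ be either $y$ or a zero of $\pi$. Identify $U_w(P)$ with the open unit disc by a coordinate $z_w$ vanishing at $P$. Let $f_{P,w}$ be $-\log|z_w|_w$ on $U_w(P)$ and $0$ on the rest of the analytic curve (the Berkovich curve if $w$ is finite). These Green functions are compatible with the action of $\mathrm{Gal}(\overline{K}/K)$. For almost all places of $K$, the disc $U_w(P)$ is the residue disc of $P$ in a fixed model of $Y$. The curvature of $f_{P,w}$ is a probability measure on the boundary of $U_w(P)$. So we obtain a semipositive, hence integrable, adelic metric on $\mathcal{O}(P)$. Call the resulting adelic line bundle $\overline{P}$. For any integrable $\overline{M}$ we have (see [11])
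\begin{equation}\tag{1.2}
\overline{P}\cdot\overline{M}=h_{\overline{M}}(P)+\int\Big(\int_Yf_{P,w}\,c_1(\overline{M})_w\Big)dw.
\end{equation}
For distinct such points $P$ and $P'$ this gives
\begin{equation}\tag{1.3}
\overline{P}\cdot\overline{P'}\geq\int f_{P',w}(P)\,dw\geq0.
\end{equation}
Since $f_{P,w}$ vanishes on the boundary of $U_w(P)$, it also gives $\overline{P}^2=\int\log|(\tau/z_w)(P)|_w\,dw$ for any $K$-rational local parameter $\tau$ at $P$. For $P=y$ take $\tau=\pi-a$. For a zero $P$ of $\pi$ apply the product formula to $(\pi/\tau^e)(P)$. With (1.1) we get
\begin{equation}\tag{1.4}
\overline{y}^2=\int\log(\eta_wr_w(a))\,dw\geq-C(H+\nu),\qquad
\overline{P}^2=\frac1e\int\log(\eta_w^er_w(0))\,dw\geq-C\nu.
\end{equation}

Let $\overline{L}$ be the pullback by $\pi$ of $\mathcal{O}(1)$ with the metric defining the Weil height. Then $\deg L=\nu$ and $\overline{L}^2=0$. At a finite place the curvature of $\overline{L}$ lies over the Gauss point, and so misses all our discs. At an archimedean place it is the pullback of the Haar measure $\mu$ of the unit circle. This misses $U_w(P)$ when $\pi(P)=0$, while
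\[
\int_Yf_{y,w}\,\pi^*\mu\leq\int\log^+\frac{1}{|z-a|_w}\,d\mu(z)\leq\log(1+|a|_w)-\log^+|a|_w\leq\log2.
\]
By (1.2), $\overline{P}\cdot\overline{L}=0$ for each zero $P$ of $\pi$, and $\overline{y}\cdot\overline{L}\leq h(a)+\log2\leq CH$.

\emph{Step 3: the Hodge index theorem.} Put $\overline{E}:=e\sum_{P\in\mathcal{E}}\overline{P}$. It has degree $\theta\nu$, and $\overline{E}\cdot\overline{L}=0$. By (1.3) and (1.4), $\overline{E}^2\geq-C\nu^3$. If $x$ meets $c$ at $w$, then by Lemma 1.3 we have $y\in U_w(P)$ for some $P\in\mathcal{E}$, and $ef_{P,w}(y)=-\log|a|_w\geq(x\cdot c)_w$. So (1.3) gives $\overline{y}\cdot\overline{E}\geq\lambda_c(x)$. For any integer $s\geq1$ the class $\overline{y}+s\overline{E}-(\nu^{-1}+s\theta)\overline{L}$ has degree zero. By Theorem 1.1,
\[
0\geq-C(H+\nu)+2s\lambda_c(x)-Cs^2\nu^3-C(\nu^{-1}+s\theta)H.
\]
Taking $s=\lceil H^{1/2}\rceil$ gives $\lambda_c(x)\leq C(\theta H+\nu^3H^{1/2})$.~$\square$

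It remains to see that $\theta_c(\phi,n)$ is small. Let $\mathfrak{n}_c$ be the ideal of $\gb$ generated by $N_c$, and let $\Lambda_c\subset\Lambda$ be the $\Z_\ell$-span of the $\Gb$-conjugates of $N_c$. Put $|\phi|_c:=\max_{N\in\Lambda_c}|\phi(N)|_\ell$. If $\mathfrak{n}_c$ is $\Gb$-stable, then $\Lambda_c$ is a lattice in $\mathfrak{n}_c$.

\textbf{Lemma 1.5.} Suppose $\mathfrak{n}_c$ is $\Gb$-stable. Then $\theta_c(\phi,n)\leq C(n|\phi|_c)^{-\delta}$ for all $n$ and all $\phi\in\Lambda^\vee$ with $|\phi|_c\neq0$.

\textbf{Proof.} Choose $Z_1,\dots,Z_r\in\gb$, with repetitions allowed, such that $\exp(\Z_\ell Z_i)\subset\Gb$ and $[Z_i,\Lambda_c]\subset\ell^2\Lambda_c$, and such that the vectors
\[
\ad(Z_1)^{j_1}\cdots\ad(Z_r)^{j_r}N_c,\qquad j_i\in\{0,1\},
\]
span $\mathfrak{n}_c$. A sufficiently small basis of $\gb$, repeated $\dim\mathfrak{n}_c$ times, will do. The $\Z_\ell$-span of these vectors contains $\ell^b\Lambda_c$ for some $b\geq0$. Let $\psi$ be a multiple of $\phi$ with $\psi(\Lambda_c)=\Z_\ell$. For $\sigma\in\Gb$ consider the function on $\Z_\ell^r$ given by
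\[
F(T):=\psi\big(\Ad(\sigma\exp(T_1Z_1)\cdots\exp(T_rZ_r))N_c\big)=\sum_ja_jT^j.
\]
We have $|a_j|_\ell\leq\ell^{-(j_1+\dots+j_r)}$ and $\|F\|:=\max|a_j|_\ell\geq\ell^{-b}$. So $F$, divided by a largest coefficient, reduces modulo $\ell$ to a non-zero polynomial of degree at most $b$.

Make the measure preserving substitution $T_i\mapsto T_i+T_r^{(b+1)^i}$ for $i<r$. The reduction then has degree less than $Q:=(b+1)^r$ in $T_r$, and its leading coefficient in $T_r$ is a non-zero constant. Fix $T_1,\dots,T_{r-1}$. By Weierstrass preparation, $|F|_\ell=\|F\|\cdot|W(T_r)|_\ell$ with $W$ monic of degree less than $Q$. If $|F|_\ell\leq\varepsilon<\ell^{-b}$, then $T_r$ lies within $(\ell^b\varepsilon)^{1/Q}$ of a root of $W$. Hence, for every $\varepsilon>0$, the set $\{T\in\Z_\ell^r\mid|F(T)|_\ell\leq\varepsilon\}$ has measure at most $Q(\ell^b\varepsilon)^{1/Q}$. Take $\varepsilon=(n|\phi|_c)^{-1}$ and average over $\sigma$. By Fubini's theorem and the invariance of Haar measure, the average is $\theta_c(\phi,n)$.~$\square$

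The next theorem extends the integrality of singular moduli, in an approximate form, to $\ell$-adic representations. The genus is arbitrary, and the constants do not depend on the degree of the point.

\textbf{Theorem 1.6.} Let $c$ be a cusp with $\mathfrak{n}_c=\gb$; for example, let $\gb$ be simple and the local monodromy at $c$ infinite. Then
\[
\lambda_c(x)\leq CH(x)^{1-\delta}\qquad\text{for all }x\in X_\rho.
\]

\textbf{Proof.} Choose a primitive $\phi\in\Lambda^\vee$ vanishing on $\mathfrak{g}_x\cap\Lambda$. By Lemma 1.3(i), $\phi(N_w)=0$ for all $w$. Since $\Lambda_c$ has finite index in $\Lambda$, we have $|\phi|_c\geq1/C$. Proposition 1.4 and Lemma 1.5 give
\[
\lambda_c(x)\leq C\big(n^{-\delta}H(x)+n^{3m^2}H(x)^{1/2}\big)
\]
for every $n$. Take for $n$ the largest power of $\ell$ not exceeding $H(x)^{1/(12m^2)}$.~$\square$

\bigskip
\textbf{\S2. An effective bound for $X_\rho$}

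Baker's method enters through the unit equation. Put $\log^*=\max(1,\log)$.

\textbf{Theorem 2.1.} (Bugeaud and Gy\H{o}ry [8, Theorem and Lemmas 1, 3]) Let $K$ be a number field of degree $d$ and absolute discriminant $\Delta$, and let $R_S$ be the regulator of its group of $S$-units. There is an effective constant $C(d)$, depending only on $d$ and $S$, with the following properties.

(i) $K$ has a fundamental system of $S$-units of height at most $C(d)R_S$.

(ii) If $\alpha_1,\alpha_2\in K^\times$ and $u_1,u_2$ are $S$-units with $\alpha_1u_1+\alpha_2u_2=1$, then
\[
h(u_1)\leq C(d)R_S(\log^*R_S)^2\max(1,h(\alpha_1),h(\alpha_2)).
\]

(iii) $R_S\leq C(d)\Delta^{1/2}(\log^*\Delta)^{d-1}$.

Part (iii) also uses the classical upper bound for the product of the class number and the regulator [19 Thm. 6.5].

We keep the normalizations of \S1. When $g=1$ we also take $k$ to contain the field of the $2$-torsion points of the Jacobian.

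\textbf{Lemma 2.2.} Suppose $g\leq1$, and let $\Sigma$ be a set of $3-2g$ cusps. Then for all $x\in X(\overline{k})$,
\[
H(x)\leq C(d)\Delta^8\Big(1+\sum_{c\in\Sigma}\lambda_c(x)\Big).
\]

\textbf{Proof.} Let $K$ be as in Theorem 2.1. For $\xi\in K\setminus\{0,1\}$ put
\[
A(\xi):=\int_{w\notin S}\big(\big|\log|\xi|_w\big|+\big|\log|1-\xi|_w\big|\big)\,dw.
\]
By the product formula, $|\int_{w\in S}\log|\xi|_w\,dw|\leq A(\xi)$. The logarithms of the $S$-units form a lattice in the space of vectors with integral zero. So by Theorem 2.1(i) we can write $\xi=\alpha_1u_1$, with $u_1$ an $S$-unit and $h(\alpha_1)\leq A(\xi)+C(d)R_S$. Write $1-\xi=\alpha_2u_2$ in the same way. Parts (ii) and (iii) then give
\begin{equation}\tag{2.1}
h(\xi)\leq C(d)\Delta^2(1+A(\xi)).
\end{equation}

If $g=0$, let $z$ be a coordinate taking $\Sigma$ to $\{0,1,\infty\}$. The cusps are disjoint outside $S$, so $A(z(x))\leq2\sum_{c\in\Sigma}\lambda_c(x)$. Apply (2.1) to $\xi=z(x)$.

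If $g=1$, take the cusp $c\in\Sigma$ as origin and choose $x'$ with $2x'=x$. The extension $k(x')/k(x)$ has degree at most $4$ and is unramified outside $S$, so $k(x')$ has absolute discriminant at most $C(d)\Delta^4$. Let $z$ be a Legendre coordinate on $\Xb$. Since the reduction outside $S$ is good and of odd characteristic, $z$ and $1-z$ have divisors $2P_1-2c$ and $2P_2-2c$ on the model, with $P_1,P_2$ of order two. As $[2]^*c$ is the sum of the four $2$-torsion sections, $A(z(x'))\leq4\lambda_c(x)$. Apply (2.1) to $\xi=z(x')$, and use $H(x)\leq C(1+h(z(x')))$.~$\square$

For $x\in X(\overline{k})$ let $\ell^{a(x)}$ be the largest power of $\ell$ dividing one of the intersection multiplicities $b_w$, with $a(x)=0$ if $x$ meets no cusp. Since $b_w\log2\leq d\,\lambda_c(x)$ when $x$ meets $c$ at $w$, we have $\ell^{a(x)}\leq CdH(x)$. Here is the main theorem.

\textbf{Theorem 2.3.} Let $X$ be a smooth geometrically connected curve of genus $g\leq1$ over a number field, and let $\rho$ be as in \S0. Assume one of the following.

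(a) $\gb$ is perfect and $\rho$ is semistable.

(b) $\gb$ is simple and at least $3-2g$ cusps have infinite local monodromy.

\noindent Then there are effectively computable constants $\kappa$ and $C(d)$ such that every $x\in X_\rho$ satisfies
\[
H(x)\leq C(d)\Delta^\kappa,
\]
and every $x\in X(\overline{k})$ with $H(x)>C(d)\Delta^\kappa$ satisfies
\[
[G:G_x]\leq C(d)\Delta^\kappa\,\ell^{\,m^2a(x)}.
\]
Here $d$ and $\Delta$ are the degree and the absolute discriminant of $k(x)/\Q$.

\textbf{Proof.} \emph{Step 1: reductions.} We may replace $k$ by a fixed finite extension, replace $\Xb$ by a fixed geometrically connected \'etale cover, and enlarge $S$. Indeed, the genus and the hypotheses are preserved, and $G$ is replaced by an open subgroup. Once $S$ is large enough, the residue field of a lift of $x$ is an extension of $k(x)$ of bounded degree which is unramified outside $S$. Its absolute discriminant is then at most $C(d)\Delta^C$, and $a(x)$ does not increase.

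In case (a), let $\Gb'\subset\Gb$ be the subgroup stabilizing every conjugate of every $\mathfrak{n}_c$. It is open and normal. It contains each $\gamma_c=\exp(N_c/e_0)$, since such an element preserves all ideals of $\gb$. So $\Gb'$ defines an \'etale cover of $\Xb_{\overline{k}}$. After passing to this cover, every $\mathfrak{n}_c$ is $\Gb$-stable. In both cases we now impose the normalizations made before Lemma 2.2.

\emph{Step 2: for every primitive $\phi\in\Lambda^\vee$ there is a set $\Sigma_\phi$ of $3-2g$ cusps such that}
\begin{equation}\tag{2.2}
\theta_c(\phi,n)\leq Cn^{-\delta}\qquad\text{for all }c\in\Sigma_\phi\text{ and all }n.
\end{equation}
In case (b), a cusp with infinite local monodromy has $N_c\neq0$ and $\mathfrak{n}_c=\gb$. Hence $|\phi|_c\geq1/C$, and Lemma 1.5 applies.

In case (a), let $\Sigma'$ be any set of at most $2-2g$ cusps. The fundamental group of $\Xb_{\overline{k}}\setminus\Sigma'$ is abelian. So $[\Gb,\Gb]$ lies in the closed subgroup generated by the conjugates of the $\gamma_c$ with $c\notin\Sigma'$. This subgroup lies in the algebraic group generated by the unipotent one-parameter groups $\exp(T\,\Ad(\sigma)N_c)$, where $\sigma\in\Gb$ and $c\notin\Sigma'$. The Lie algebra of that algebraic group is generated by the elements $\Ad(\sigma)N_c$ (Borel [6 Thm. 7.6]). Therefore
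\[
\gb=[\gb,\gb]\subset\sum_{c\notin\Sigma'}\mathfrak{n}_c.
\]
Thus there is an integer $b$ such that $\ell^b\Lambda\subset\sum_{c\notin\Sigma'}\Lambda_c$ for all such $\Sigma'$. It follows that at least $3-2g$ cusps satisfy $|\phi|_c\geq\ell^{-b}$, for otherwise we could take $\Sigma'$ to be the set of those that do. Lemma 1.5 gives (2.2).

\emph{Step 3: inertia spans a large lattice.} Let $x\in X(\overline{k})$, put $H=H(x)$, and let $\Lambda_x\subset\Lambda$ be the $\Z_\ell$-span of all the $N_w$. Suppose $n\Lambda\not\subset\Lambda_x$. By the theory of elementary divisors there is a primitive $\phi$ with $\phi(\Lambda_x)\subset n\Z_\ell$. Apply Proposition 1.4 and (2.2) to each cusp in $\Sigma_\phi$, and insert the result in Lemma 2.2. This gives an effective $C_1(d)\geq1$ with
\[
H\leq C_1(d)\Delta^8\big(n^{-\delta}H+n^{3m^2}H^{1/2}\big).
\]
Now fix $n$ to be the least power of $\ell$ with $C_1(d)\Delta^8n^{-\delta}\leq1/2$, so that $n\leq C(d)\Delta^{8/\delta}$. The last inequality becomes
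\[
H\leq\big(2C_1(d)\Delta^8n^{3m^2}\big)^2\leq C(d)\Delta^\kappa.
\]
So every $x$ of larger height satisfies $n\Lambda\subset\Lambda_x$. By Lemma 1.3(i) such a point has $\gb\subset\mathfrak{g}_x$, and is not in $X_\rho$.

\emph{Step 4: the index.} Suppose $n\Lambda\subset\Lambda_x$. Put $q:=\ell^{a(x)+2}n$ and $\mathfrak{l}:=q\Lambda_x$. Then
\[
[\mathfrak{l},\mathfrak{l}]\subset q^2\Lambda\subset\ell^2qn\Lambda\subset\ell^2\mathfrak{l}.
\]
Hence $\exp(\mathfrak{l})$ is a uniform pro-$\ell$ group, topologically generated by the exponentials of any basis of $\mathfrak{l}$ [15 Thm. 9.8]. A basis can be chosen among the $qN_w$. Since $q/b_w\in\Z_\ell$, Lemma 1.3(i) gives $\exp(qN_w)\in G_x$. So $\exp(\mathfrak{l})\subset G_x$. If $\sigma\in\Gb$ and $\sigma\equiv1\bmod qn$, then $\log\sigma\in qn\Lambda\subset\mathfrak{l}$, and so $\sigma\in G_x$. Therefore
\[
[G:G_x]=[G:\Gb G_x]\,[\Gb:\Gb\cap G_x]\leq d\,(\ell^{a(x)+2}n^2)^{m^2}.
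\]
This is the required bound, after enlarging $C(d)$ and $\kappa$.~$\square$

The first corollary makes effective, for semistable families in genus at most one, the finite set $X_E$ of [18 Cor. 1.5].

\textbf{Corollary 2.4.} Let $X$ be a smooth geometrically connected curve of genus at most one over a number field $k$, and let $E$ be an abelian scheme over $X$ with semistable reduction at every cusp. There are effective constants $\kappa$ and $C(d)$, independent of $\ell$, such that for every $x\in X(\overline{k})$ with $H(x)>C(d)\Delta^\kappa$ and every prime $\ell$, the $\ell$-adic Galois image of $E_x$ is open in that of the generic fibre.

\textbf{Proof.} Let $\rho$ be the representation on the $2$-adic Tate module. Its local monodromies are unipotent by semistability, and $\gb$ is semisimple (Deligne [13 Cor. 4.2.9]). So Theorem 2.3(a) bounds $X_\rho$. By [18 Thm. 1.4], the exceptional set for any other prime $\ell$ is equal to $X_\rho$.~$\square$

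\textbf{Corollary 2.5.} Let $\{V_x\}$ be a Lefschetz pencil over a number field with fibres of odd dimension $r$. Let $X\subset\mathbb{P}^1$ be the locus of smooth fibres, and let $\rho$ be the representation on $H^r$ with $\ell$-adic coefficients. Then the conclusions of Theorem 2.3 hold for $\rho$. Suppose moreover that the $V_x$ are hypersurfaces in $\mathbb{P}^{r+1}$. Then for every $x\in X(\overline{k})$ with $H(x)>C(d)\Delta^\kappa$, the Galois action on the $\ell$-adic cohomology of $V_x$ is semisimple, and the $\ell$-adic Tate conjecture holds for all powers of $V_x$.

\textbf{Proof.} By the Picard--Lefschetz formula the local monodromies are unipotent, and $\gb$ is semisimple as above. So Theorem 2.3(a) applies. For hypersurfaces $\gb=\mathfrak{sp}(H^r)$ [14 Thm. 5.10], and the rest of the cohomology is spanned by powers of the hyperplane class. If $x\notin X_\rho$, then $\mathfrak{g}_x\supset\mathfrak{sp}(H^r)$, so $H^r$ is irreducible or zero. The invariants of $\mathfrak{sp}(H^r)$ in tensor powers of $H^r$ are spanned by products of copies of the class dual to the intersection form. That class is the diagonal minus a combination of products of hyperplane classes, so it is algebraic.~$\square$

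\textbf{Question.} By [9], the index $[G:G_x]$ is bounded on $X(k)\setminus X_\rho$. Under the hypotheses of Theorem 2.3, can it be bounded effectively without the factor $\ell^{\,m^2a(x)}$?

\end{document}
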